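\documentclass{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\A}{\mathcal{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\reg}{reg}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\title{Terao's conjecture for flexible line arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rigidity theory produces families of line arrangements with constant intersection lattice in which the module of logarithmic derivations changes at special positions. Such families have been proposed as a source of counterexamples to Terao's conjecture.

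We prove that there is an absolute constant $C$ such that, in characteristic zero, Terao's conjecture holds for every lattice of a line arrangement with more than $C$ independent infinitesimal deformations. There is no restriction on the number of lines or on the multiplicities of the points. We also prove that if the lattice of a line arrangement has one free realization, then all of its realizations are formal. This answers a question of DiPasquale, Sidman, and Traves.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:Intro}

Let $\A$ be an arrangement of $n$ lines in $\bbP^2$ over a field of characteristic zero, and let $D(\A)$ be its module of logarithmic derivations. The arrangement is \textit{free} when $D(\A)$ is a free module. Terao's conjecture~\cite[Conjecture~4.138]{OT} predicts that freeness is decided by the intersection lattice. In this paper we prove the conjecture for all lattices whose realizations have more than a fixed number of degrees of freedom.

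Our starting point is the work of DiPasquale, Sidman, and Traves~\cite{DST}. In Ziegler's example~\cite{Zie}, the Betti numbers of $D(\A)$ jump when six triple points move onto a conic. The authors of~\cite{DST} trace this jump to the appearance of a non-trivial parallel redrawing, or equivalently to a failure of \textit{formality}, and they obtain many similar families from frameworks. Free arrangements are formal~\cite{Yuz}, so a lattice with one free and one non-formal realization would refute Terao's conjecture. They ask whether such a lattice arises from a generically rigid graph~\cite[Question~8.4]{DST}, and more broadly they suggest searching for a counterexample among the special positions of movable configurations.

We show that the first route is closed for all line arrangements, and that the second is closed once the configuration has enough parameters. Write $T(\A)$ for the space of infinitesimal deformations of the lines that preserve all concurrences (Definition~\ref{defn:spaces}).

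\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $L$ be the intersection lattice of a free line arrangement in characteristic zero, and let $\A$ be any realization of $L$ in characteristic zero.
\begin{enumerate}
\item $\A$ is formal.
\item If $\dim T(\A)>C$, then every realization of $L$ in characteristic zero is free.
\end{enumerate}
In particular, Terao's conjecture holds in characteristic zero for every lattice of rank three whose complex realization space has dimension greater than $C$.
\end{thm}

We do not settle Terao's conjecture for line arrangements. Lattices with few deformations, including the rigid ones, remain open. Our constant is also large, although $C=15$ suffices if no point lies on more than $(n+7)/4$ lines.

The conjecture is known for at most $14$ lines over any field~\cite{BK}, and for at most $18$ complex lines~\cite{AS1,AS2,MSS}. Tsujie recently disproved it over $\mathbb{F}_{121}$~\cite{Tsu}. Over $\CC$, the stronger statement that the lattice determines the generic splitting type fails within a one-parameter family~\cite{AAS}. Theorem~\ref{thm:main} is also related to Yoshinaga's question~\cite{Yos14} of whether every free arrangement is inductively free or rigid. The one-parameter families in~\cite{ACKN} give a negative answer. Corollary~\ref{cor:trichotomy} shows that a weaker alternative does hold.

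Our main estimate comes from choosing a balanced Hermitian metric. The idea goes back to the scaling method for Sylvester--Gallai problems in~\cite{BDWY}. De Borbon and Panov use such metrics in their work on the Miyaoka--Yau inequality for stable weighted arrangements~\cite{dBP1,dBP2}. The closest earlier result is due to Dvir, Garg, Oliveira, and Solymosi~\cite{DGOS}. They bound the degrees of freedom of a point configuration with many collinear triples, assuming that the triples through each point are well spread. Theorem~\ref{thm:formal} and Proposition~\ref{prop:small} below are variants of the inequalities in these papers. A potential counterexample to Terao's conjecture need not be well spread, since almost half of its lines may pass through one point. In this generality the bound on degrees of freedom is false (Example~\ref{exm:cyclotomic}). Most of our work goes into identifying the exceptions and proving the conjecture for them.

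The paper is organized as follows. In Section~\ref{sec:Crowded} we use results of Abe to reduce to \textit{crowded} arrangements, in which each line has at most $(n-1)/2$ intersection points. In Section~\ref{sec:Inequality} we prove an inequality that applies to both perspective representations and deformations, and in Section~\ref{sec:Formality} we deduce formality. In Section~\ref{sec:OnePoint} we bound $\dim T(\A)$ when at most one point has multiplicity close to $n/2$. In Section~\ref{sec:TwoPoints} we treat two such points by studying growth in the affine group. We prove Theorem~\ref{thm:main} in Section~\ref{sec:Terao} and close with some questions.

\section{Freeness and crowded arrangements}\label{sec:Crowded}

An arrangement is defined over a finitely generated field, and field extensions do not affect the properties we consider. We therefore work over $\CC$. Pencils are free and formal, so we assume that $\A$ is \textit{essential}, meaning that no point lies on all of its lines.

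For $H\in\A$, let $\alpha_H$ be a defining linear form and let $n_H$ be the number of intersection points on $H$. Let $m_p$ be the number of lines through an intersection point $p$. Each of the other lines meets $H$ once, so
\begin{equation}\label{eq:count}
\sum_{p\in H}(m_p-2)=n-1-n_H.
\end{equation}
The reduced characteristic polynomial
\[
\chi_0(\A,t)=t^2-(n-1)t+\sum_p(m_p-1)-(n-1)
\]
depends only on the lattice. If $\A$ is free with exponents $(1,d_1,d_2)$, where $d_1\le d_2$, then $\chi_0(\A,t)=(t-d_1)(t-d_2)$~\cite[Theorem~4.137]{OT}. In particular $d_1\le (n-1)/2$.

\begin{thm}[Abe {\cite[Theorem~1.1]{Abe16}, \cite[Corollary~1.2]{Abe14}}]\label{thm:Abe}
\leavevmode
\begin{enumerate}
\item If $n_H-1$ is a root of $\chi_0(\A,t)$ for some $H\in\A$, then $\A$ is free.
\item Suppose $\A$ is free with exponents $(1,d_1,d_2)$. Then each $H\in\A$ has $n_H\le d_1+1$ or $n_H=d_2+1$. Each line not in $\A$ meets $\A$ in at least $d_1+1$ points.
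\end{enumerate}
\end{thm}

An arrangement as in (1) is called \textit{divisionally free}. This is a property of the lattice.

The \textit{Ziegler restriction} of $\A$ to $H\in\A$ is the rank two multi-arrangement in which each intersection point $p\in H$ has multiplicity $m_p-1$. It is always free.

\begin{thm}[Yoshinaga {\cite[Corollary~3.3]{Yos05}}]\label{thm:Yoshinaga}
Let $(e_1,e_2)$ be the exponents of the Ziegler restriction of $\A$ to one of its lines. Then $\A$ is free if and only if $\chi_0(\A,0)=e_1e_2$.
\end{thm}

\begin{defn}
An essential arrangement of $n$ lines is \textit{crowded} if $n_H\le (n-1)/2$ for all of its lines $H$.
\end{defn}

If $H$ does not pass through $p$, then $m_p\le n_H$. Together with~\eqref{eq:count}, this shows that a crowded arrangement satisfies
\begin{equation}\label{eq:crowded}
m_p\le \frac{n-1}{2}\ \text{ for all } p,
\qquad
\sum_{p\in H}(m_p-2)\ge \frac{n-1}{2}\ \text{ for all } H.
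\end{equation}

\begin{lem}\label{lem:reduction}
Suppose that the lattice of $\A$ has a free realization and that $\A$ is not divisionally free.
\begin{enumerate}
\item $\A$ is crowded.
\item Let $O_1\ne O_2$ be intersection points, and let $c$ be the number of lines of $\A$ through neither. If $c+2\le m_{O_1}$, then the line $O_1O_2$ belongs to $\A$.
\end{enumerate}
\end{lem}
\begin{proof}
Both statements concern only the lattice, so we may assume that $\A$ is free. Theorem~\ref{thm:Abe} gives $n_H\le d_1$ for every $H$, which proves (1). In (2), if $O_1O_2$ were not in $\A$, it would meet $\A$ in at most $c+2\le m_{O_1}\le d_1$ points. This contradicts Theorem~\ref{thm:Abe}~(2).
\end{proof}

\section{Perspective representations and infinitesimal deformations}\label{sec:Inequality}

In this section we introduce two spaces of motions of $\A$ and prove one inequality for both. We fix a vector in $\CC^3$ representing each intersection point $p$, and we denote it by $p$ as well.

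\begin{defn}\label{defn:spaces}
Let $P(\A)$ be the space of tuples of scalars $(\lambda_H)_{H\in\A}$ such that for each intersection point $p$ there is a vector $v_p\in\CC^3$ with
\[
\lambda_H=\alpha_H(v_p)\quad\text{for all } H\ni p.
\]
Let $T(\A)$ be the space of tuples $(\beta_H)_{H\in\A}$, where $\beta_H$ is a linear form modulo $\alpha_H$, such that for each intersection point $p$ there is a vector $v_p\in\CC^3$ with
\[
\beta_H(p)=\alpha_H(v_p)\quad\text{for all } H\ni p.
\]
\end{defn}

The space $P(\A)$ parameterizes the weak perspective representations of $\A$ in the sense of~\cite[Section~3]{DST}. It is the annihilator of the relations of length three among the $\alpha_H$. Hence $\dim P(\A)\ge 3$, with equality exactly when these relations generate all relations, that is, when $\A$ is \textit{formal}.

The condition defining $T(\A)$ says that the lines $\alpha_H-t\beta_H$ with $H\ni p$ pass through $p+tv_p$ modulo $t^2$. Thus $T(\A)$ contains the tangent space at $\A$ of the realization space of the lattice. We do not factor out projective transformations, which account for eight dimensions when $\A$ has four lines in general position.

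On either space, let $\pi_H$ be the projection onto the coordinate indexed by $H$. For $p\in H$, let $\varphi_{H,p}$ be the linear functional $\lambda_H$ on $P(\A)$, or $\beta_H(p)$ on $T(\A)$. It factors through $\pi_H$. Any two lines through $p$ span the pencil of lines through $p$, so
\begin{equation}\label{eq:local}
\varphi_{H,p}\in\operatorname{span}(\varphi_{H',p},\varphi_{H'',p})
\quad\text{whenever } p\in H\cap H'\cap H''\text{ and } H'\ne H''.
\end{equation}

For a subspace $W$ of $P(\A)$ or $T(\A)$, put
\[
r(W)=\sum_{H\in\A}\dim\pi_H(W),
\qquad
\rho_H(W)=\sum_{\substack{p\in H\\ \varphi_{H,p}|_W\ne0}}(m_p-2).
\]
The \textit{slope} of a non-zero subspace $W$ is $r(W)/\dim W$.

\begin{defn}
A non-zero subspace $W$ of $W_0$ is \textit{extremal} in $W_0$ if its slope is as small as possible and, subject to this, its dimension is as small as possible.
\end{defn}

If $W$ is extremal in $W_0$ with slope $\sigma$, then for every $W'\subseteq W$ we have
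\begin{equation}\label{eq:extremal}
\dim W_0\le \frac{r(W_0)}{\sigma},
\qquad
r(W)-r(W')\le\sigma\,(\dim W-\dim W').
\end{equation}

The next lemma is King's theorem on stable quiver representations~\cite[Proposition~6.5]{King}, applied to the star-shaped representation formed by the maps $W\to\pi_i(W)$.

\begin{lem}\label{lem:balance}
Let $\pi_1,\ldots,\pi_n$ be linear maps on a non-zero finite-dimensional complex vector space $W$, and define $\sigma$ by $\sum_i\dim\pi_i(W)=\sigma\dim W$. Suppose that $\sum_i\dim\pi_i(W')>\sigma\dim W'$ for every proper non-zero subspace $W'$. Then $W$ has a Hermitian inner product for which the orthogonal projections onto the subspaces $(\ker\pi_i)^\perp$ add up to $\sigma$ times the identity.
\end{lem}

\begin{prop}\label{prop:inequality}
Let $W$ be extremal, with slope $\sigma$, in some subspace of $P(\A)$ or $T(\A)$. Then
\[
\sum_{H\in\A}\rho_H(W)\le 2(\sigma-1)\,r(W).
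\]
\end{prop}
\begin{proof}
We restrict all maps to $W$. Choose an inner product as in Lemma~\ref{lem:balance}, and let $E_H$ be the orthogonal projection onto $(\ker\pi_H)^\perp$. Summing over ordered pairs, we have
\begin{equation}\label{eq:trace}
\sum_{H\ne H'}\tr(E_HE_{H'})=\sigma^2\dim W-r(W)=(\sigma-1)\,r(W),
\end{equation}
and every term is non-negative.

Fix a point $p$ of multiplicity $m\ge3$, and let $k$ be the number of lines through $p$ with $\varphi_{H,p}\ne0$. We claim that the pairs meeting at $p$ contribute at least $k(m-2)/2$ to~\eqref{eq:trace}.

For each of these $k$ lines, let $u_H$ be a unit vector orthogonal to $\ker\varphi_{H,p}$. It lies in the image of $E_H$, so
\[
\tr(E_HE_{H'})\ge|\langle u_H,u_{H'}\rangle|^2.
\]
By~\eqref{eq:local}, $k$ is $0$, $m-1$, or $m$. If $k=m-1$, then the $u_H$ are proportional, and the contribution is at least $k(k-1)=k(m-2)$. If $k=m$, then their Gram matrix has trace $m$ and rank at most two. The squared absolute values of its entries therefore add up to at least $m^2/2$. Removing the diagonal leaves at least $m(m-2)/2$. This proves the claim.

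Each pair of lines meets at one point, and the numbers $k(m-2)$ add up to $\sum_H\rho_H(W)$. The result follows from~\eqref{eq:trace}.
\end{proof}

\section{Formality of the realizations of a free lattice}\label{sec:Formality}

We first apply Proposition~\ref{prop:inequality} to perspective representations. For stable arrangements of rank $s$, the following bound holds on average over the hyperplanes~\cite{dBP1}. Passing to an extremal subspace lets us dispense with stability.

\begin{thm}\label{thm:formal}
If $\dim P(\A)=s$, then some line of $\A$ has $n_H\ge(1-2/s)\,n+1$. In particular, crowded arrangements are formal.
\end{thm}
\begin{proof}
Let $W$ be extremal in $P(\A)$. Its slope satisfies $\sigma\le n/s$. There are exactly $r(W)$ lines with $\pi_H(W)\ne0$, and each has $\rho_H(W)=n-1-n_H$ by~\eqref{eq:count}. By Proposition~\ref{prop:inequality}, one of them satisfies $n-1-n_H\le 2(n/s-1)$, which is the stated bound. If $\A$ is not formal, then $s\ge4$ and this line has $n_H\ge n/2+1$.
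\end{proof}

\begin{exm}
The ten lines of a generic Desargues configuration form a plane section of the braid arrangement of rank four, so they are not formal. Each contains three triple points and three double points. Thus the bound $n/2+1$ is attained.
\end{exm}

\begin{cor}\label{cor:formal}
If the lattice of $\A$ has a free realization, then $\A$ is formal.
\end{cor}
\begin{proof}
If $\A$ is divisionally free, then it is free and hence formal~\cite{Yuz}. Otherwise it is crowded by Lemma~\ref{lem:reduction}, and Theorem~\ref{thm:formal} applies.
\end{proof}

\begin{remark}
Corollary~\ref{cor:formal} answers~\cite[Question~8.4]{DST} in the negative. It also constrains the Jacobian ideal $J$ of every realization of such a lattice. By~\cite[Corollaries~6.3 and~7.8]{DST}, we have $(J^{\mathrm{sat}}/J)_{n-1}=0$, and $\reg D_0(\A)\le n-3$ if $\A$ is irreducible. Here $D_0(\A)$ is the complement of the Euler summand in $D(\A)$.

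For irreducible $\A$, Bath~\cite{Bath} shows that the roots of the Bernstein--Sato polynomial are determined by the lattice and by whether $(J^{\mathrm{sat}}/J)_{n-1}$ vanishes. These roots are therefore the same for all realizations of the lattice of an irreducible free line arrangement.
\end{remark}

\section{Deformations with at most one large point}\label{sec:OnePoint}

Unlike a perspective representation, a deformation can rotate a line about one of its intersection points. Let $W\subseteq T(\A)$. If $\dim\pi_H(W)=2$, then none of the functionals $\varphi_{H,p}$ vanishes on $W$. If $\dim\pi_H(W)=1$, then at most one of them does, and the corresponding point is lost from the sum $\rho_H(W)$. This loss is harmless when multiplicities are moderate; compare~\cite{DGOS}.

\begin{prop}\label{prop:small}
If $\A$ is crowded and $m_p\le(n+7)/4$ for all $p$, then
\[
\dim T(\A)\le \frac{16n}{n+7}<16.
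\]
\end{prop}
\begin{proof}
Let $W$ be extremal in $T(\A)$ with slope $\sigma$. By~\eqref{eq:crowded} and the preceding observation, $\rho_H(W)\ge\frac{n-1}{4}\dim\pi_H(W)$ for every $H$. Proposition~\ref{prop:inequality} gives $\sigma\ge(n+7)/8$. Now apply~\eqref{eq:extremal} with $r(T(\A))\le2n$.
\end{proof}

A line rotating about a point of multiplicity close to $n/2$ may contribute almost nothing to Proposition~\ref{prop:inequality}. When there is only one such point, we can compensate by examining the effect of fixing a single line.

\begin{prop}\label{prop:one}
Let $\A$ be crowded, let $O$ be an intersection point, and let $0<\varepsilon\le1/2$. If $m_p\le(1/2-\varepsilon)n$ for all $p\ne O$, then
\[
\dim T(\A)\le 10\varepsilon^{-2}+2.
\]
\end{prop}
\begin{proof}
Let $W_0\subseteq T(\A)$ be the subspace on which $\varphi_{H,O}=0$ for all $H\ni O$. By~\eqref{eq:local} it has codimension at most two. We may assume that $W_0\ne0$. Let $W$ be extremal in $W_0$ with slope $\sigma$. Call a line $H$ \textit{active} if $O\notin H$ and $\pi_H(W)\ne0$.

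We first check that an active line exists. Take $H$ with $\pi_H(W)\ne0$, and suppose that $O\in H$. By~\eqref{eq:crowded}, $H$ contains a point $p\ne O$ with $m_p\ge3$. Since $\varphi_{H,O}$ vanishes on $W$, the functional $\varphi_{H,p}$ does not. By~\eqref{eq:local}, another line $H'$ through $p$ has $\varphi_{H',p}|_W\ne0$, and $H'$ is active.

Every active line satisfies
\[
\rho_H(W)\ge\frac{n-1}{2}-\big((1/2-\varepsilon)n-2\big)\ge\varepsilon n.
\]
Since $r(W)\le2n$, Proposition~\ref{prop:inequality} shows that there are at most $4\sigma/\varepsilon$ active lines.

Now fix an active line $H$ and put $W'=W\cap\ker\pi_H$. Let $p\in H$ be a point with $\varphi_{H,p}|_W\ne0$. By~\eqref{eq:local} there are two possibilities.
\begin{enumerate}
\item Exactly one line $H_0$ through $p$ has $\varphi_{H_0,p}|_W=0$. Then all of the functionals at $p$ vanish on $W'$. Hence $\dim\pi_{H'}(W')<\dim\pi_{H'}(W)$ for each of the $m_p-2$ lines $H'$ through $p$ other than $H$ and $H_0$.
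\item No functional at $p$ vanishes on $W$. At most one line joins $p$ to $O$, so at least $m_p-2$ lines through $p$ other than $H$ are active.
\end{enumerate}
Different points of $H$ give different lines. By~\eqref{eq:extremal}, the number of lines arising in (1) is at most $r(W)-r(W')\le2\sigma$. Therefore
\[
\varepsilon n\le\rho_H(W)\le2\sigma+\frac{4\sigma}{\varepsilon}\le\frac{5\sigma}{\varepsilon}.
\]
Using~\eqref{eq:extremal} again, we obtain $\dim W_0\le 2n/\sigma\le10\varepsilon^{-2}$.
\end{proof}

\section{Two large points and growth in the affine group}\label{sec:TwoPoints}

A crowded arrangement with two points of multiplicity close to $n/2$ can have arbitrarily many deformations.

\begin{defn}
An arrangement is \textit{cyclotomic} if, in suitable affine coordinates, each of its lines is vertical, horizontal, the line at infinity, or of the form $y=\zeta x$ with $\zeta$ a root of unity.
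\end{defn}

\begin{exm}\label{exm:cyclotomic}
Let $N\ge4$, and let $X\subset\CC^*$ be a union of $k$ cosets of the group $\mu_N$ of $N$th roots of unity. Take the lines $x=u$ and $y=u$ for $u\in X$, the lines $y=\zeta x$ for $\zeta\in\mu_N$, and the line at infinity. Then $n=2kN+N+1$ and every line has at most $kN+2$ points, so the arrangement is crowded. The cosets can be moved independently, so $\dim T(\A)\ge k$.
\end{exm}

We will show that only cyclotomic arrangements behave in this way. Throughout this section $\A$ is crowded, $n\ge1000$, and $O_1,O_2$ are distinct points of multiplicity greater than $0.499n$.

Choose affine coordinates in which the lines through $O_1$ are vertical and those through $O_2$ are horizontal. Apart from the line at infinity, which may or may not belong to $\A$, the lines of $\A$ are
\[
x=u\quad(u\in X),\qquad y=v\quad(v\in Y),\qquad y=g(x)\quad(g\in G).
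\]
Here $X,Y\subset\CC$, and $G$ is a set of invertible affine maps of $\CC$. Let $\lambda_g$ be the slope of the line $y=g(x)$, and put $a=|X|$, $b=|Y|$, and $c=|G|$.

We have $n-1\le a+b+c\le n$ and $a,b\ge0.498n$, so $a,b\ge100c$. A horizontal line has at least $a+1$ points and a vertical line has at least $b+1$. Thus $a+b+2\le n-1$, which gives $c\ge2$. We fix an element $g_0\in G$.

The line $y=g(x)$ has at least $|g(X)\cup Y|$ points. Since $\A$ is crowded, the symmetric difference of these two sets satisfies
\begin{equation}\label{eq:defect}
|g(X)\,\triangle\,Y|=2\,|g(X)\cup Y|-a-b\le c\qquad(g\in G).
\end{equation}

Let $T_1\subseteq T(\A)$ be the subspace on which all of the functionals at $O_1$ and $O_2$ vanish. It has codimension at most four. An element of $T_1$ is determined by velocities $\dot u$ and $\dot v$ for the vertical and horizontal lines, together with an affine function $\dot g$ for each $g\in G$. These satisfy
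\begin{equation}\label{eq:velocity}
\dot v=\lambda_g\dot u+\dot g(u)\qquad\text{whenever } u\in X,\ v\in Y,\ g(u)=v.
\end{equation}
Let $T_0\subseteq T_1$ be the subspace on which every $\dot g$ is zero. We bound $T_1/T_0$ and $T_0$ separately.

We use two standard results. The first is a consequence of the Szemer\'edi--Trotter theorem over $\CC$~\cite{Toth}; its application to affine maps follows Elekes~\cite{Ele}.
\begin{enumerate}
\item[(ST)] There is an absolute constant $C_1$ such that, for any $X\subset\CC$ with $|X|=a\ge4$, at most $C_1a$ lines contain $3a/4$ or more points of $X\times X$.
\end{enumerate}
The second is Freiman's lemma~\cite[Lemma~5.13]{TV}.
\begin{enumerate}
\item[(F)] If a finite subset $F$ of a real vector space has affine dimension $k$, then $|F+F|\ge(k+1)|F|-\binom{k+1}{2}\ge k|F|/2$.
\end{enumerate}

We also need two facts about groups. The proof of the second is the averaging argument of Coulhon and Saloff-Coste~\cite{CSC}.

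\begin{lem}\label{lem:growth}
Let $\Gamma$ be a group generated by a finite set $S$ with $1\in S=S^{-1}$.
\begin{enumerate}
\item For each integer $R\ge1$, either $S^R=\Gamma$ or $|S^R|\ge R|S|/3$.
\item Suppose $\Gamma$ acts freely on a set containing the finite subset $F$. Let $\delta>0$ satisfy $|F|\ge3\delta$, $|S|>27\delta$, and $|sF\setminus F|\le\delta$ for all $s\in S$. Then $\Gamma$ is finite, and $F$ contains more than half of some orbit.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), if $S^R\ne\Gamma$, then the Cayley graph contains a geodesic $1=\gamma_0,\ldots,\gamma_{R+1}$. The sets $\gamma_{3i}S$ with $3i+1\le R$ are disjoint subsets of $S^R$, and there are at least $R/3$ of them.

For (2), put $R=\lfloor|F|/(3\delta)\rfloor$, so that $R\ge|F|/(6\delta)$. Each element of $S^R$ maps at least $2|F|/3$ elements of $F$ into $F$. Since the action is free, there are at most $|F|^2$ pairs $(\gamma,f)\in\Gamma\times F$ with $\gamma f\in F$. Hence
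\[
|S^R|\le 3|F|/2<R|S|/3,
\]
and $\Gamma=S^R$ by (1). By averaging, some $f\in F$ is mapped into $F$ by at least two thirds of the elements of $\Gamma$.
\end{proof}

\begin{prop}\label{prop:slanted}
Put $K=432C_1$. Then $\dim(T_1/T_0)\le4K+3$.
\end{prop}
\begin{proof}
Let $W$ be any subspace of $T_1$. Form the ring $B=\CC\oplus W^*$, in which $W^*$ is an ideal of square zero. Regarding the velocities as linear functions on $W$, we obtain elements $\tilde u=u+\dot u$ and $\tilde v=v+\dot v$ of $B$, and invertible affine maps $\tilde g=g+\dot g$ of $B$. By~\eqref{eq:velocity}, $\tilde g(\tilde u)=\tilde v$ whenever $g(u)=v$. Put
\[
\tilde X=\{\tilde u:u\in X\},\qquad S=\{\tilde g^{-1}\tilde h: g,h\in G\},
\]
and let $\Gamma$ be the group generated by $S$. Note that $|S|\ge c$. We claim that
\begin{equation}\label{eq:doubling}
\Gamma\text{ is finite}\qquad\text{or}\qquad|S^9|\le K|S|.
\end{equation}

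By~\eqref{eq:defect}, each element of $S$ maps all but at most $2c$ elements of $\tilde X$ into $\tilde X$. Let $R=\lfloor a/(72c)\rfloor$, so that $R\ge a/(144c)$. Each element of $S^{9R}$ then maps at least $3a/4$ elements of $\tilde X$ into $\tilde X$.

Suppose two elements of $S^{9R}$ agree modulo $W^*$. There are at least two elements of $\tilde X$ that both of them map into $\tilde X$. Distinct elements of $\tilde X$ differ by a unit of $B$, so the two maps agree at these elements and are therefore equal. Thus $S^{9R}$ embeds in the set of lines counted in (ST), and $|S^{9R}|\le C_1a$. If $\Gamma$ is infinite, then Lemma~\ref{lem:growth}~(1) applied to $S^9$ gives $|S^9|\le3C_1a/R\le Kc$. This proves~\eqref{eq:doubling}.

We first take $W=T_1$ and control the linear coefficients. Write the linear coefficient of $\gamma\in\Gamma$ as $\lambda(\gamma)(1+\tau(\gamma))$, with $\lambda(\gamma)\in\CC^*$ and $\tau(\gamma)\in W^*$. The map $\tau$ is a homomorphism to the additive group of $W^*$. Let $F=\tau(S)$, which contains zero, and let $k_1$ be the dimension of its complex span. Some fiber of $\tau$ contains at least $|S|/|F|$ elements of $S$, and $\tau(S^2)=F+F$. By (F),
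\[
|S^3|\ge|F+F|\cdot\frac{|S|}{|F|}\ge\frac{k_1|S|}{2}.
\]
If $\Gamma$ is finite, then $k_1=0$. So $k_1\le2K$ in both cases of~\eqref{eq:doubling}.

Now repeat the construction with $W$ equal to the common kernel of these functionals, which has codimension $k_1$ in $T_1$. Every element of the new group $\Gamma$ has linear coefficient $\lambda(\gamma)\in\CC^*$. Let $F'\subset B$ be the set of elements $f$ such that translation by $f$ lies in $S^4$, and let $k_2$ be the dimension of its complex span. Two elements of $S$ with the same linear coefficient differ by a translation in $S^2$, so $|S|\le|\lambda(S)|\,|F'|$. Composing one element of $S$ for each value of $\lambda$ with the translations by $F'+F'$ gives
\[
|S^9|\ge|\lambda(S)|\,|F'+F'|\ge\frac{k_2|S|}{2}.
\]
A finite group contains no non-trivial translation, so $k_2\le2K$ in both cases of~\eqref{eq:doubling}.

Next we find $x_0\in B$ such that $s(x_0)-x_0$ lies in the span of $F'$ for all $s\in S$. If $\lambda(S)=\{1\}$, any $x_0$ will do. Otherwise choose $s_0\in S$ with $\lambda(s_0)\ne1$, and let $x_0$ be its fixed point. This choice works because the commutator $s_0ss_0^{-1}s^{-1}\in S^4$ is the translation by $(\lambda(s_0)-1)(s(x_0)-x_0)$.

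Finally, consider the $W^*$-components of $x_0$, of the elements of $F'$, and of the two coefficients of $\tilde g_0$. Their common kernel has codimension at most $k_2+3$ in $W$. On this kernel $\tilde g_0$ and all elements of $S$ have zero velocity. Since $\tilde g\in\tilde g_0S$ for every $g$, the kernel lies in $T_0$. Hence $\dim(T_1/T_0)\le k_1+k_2+3\le4K+3$.
\end{proof}

The remaining deformations move only vertical and horizontal lines. We show that if there are many of them, then the lattice determines the directions of the other lines up to Galois conjugation.

\begin{prop}\label{prop:cyclotomic}
Suppose $\dim T_0\ge550$. Then $\A$ is cyclotomic. If the line at infinity belongs to $\A$, then the Ziegler restriction to this line has the same exponents in every realization of the lattice of $\A$.
\end{prop}
\begin{proof}
Form a bipartite graph on $X\sqcup Y$ with one edge from $u$ to $v$ for each $g\in G$ such that $g(u)=v$. By~\eqref{eq:velocity}, an element of $T_0$ is determined on a connected component by its value at one vertex, and it is either identically zero or nowhere zero there. Call a component \textit{movable} if some element of $T_0$ is non-zero on it. There are at least $550$ movable components, which we denote by $X_i\sqcup Y_i$.

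We first show that these components are large. If two lines of $G$ meet on the line $x=u$, then their common point does not move, so $\dot u=0$ throughout $T_0$. Hence for $u\in X_i$ the $c$ values $g(u)$ are distinct, and the line $x=u$ has exactly $1+b+c-\deg u$ points. Since $1+b+c\ge n-a>(n-1)/2$, we have $\deg u\ge1$. The analogous statements hold for $v\in Y_i$. Taking $u\in X_i$ and $v\in Y_i$, we obtain
\[
(1+b+c-\deg u)+(1+a+c-\deg v)\le n-1\le a+b+c.
\]
It follows that
\begin{equation}\label{eq:size}
|X_i|+|Y_i|\ge\deg u+\deg v>c.
\end{equation}

For a fixed $g\in G$, the sets $g(X_i)\,\triangle\,Y_i$ are disjoint subsets of $g(X)\,\triangle\,Y$. Say that $g$ is \textit{good} for $i$ if $|g(X_i)\,\triangle\,Y_i|\le c/110$. By~\eqref{eq:defect}, each $g$ fails to be good for fewer than $110$ indices. Consequently there are fewer than $220$ indices for which more than half of $G$ fails to be good.

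Given $g_1,g_2\in G$, we can therefore choose $i$ so that the set $G_i$ of elements good for $i$ contains $g_0,g_1,g_2$ and has at least $c/2$ elements. Put $\delta=c/55$. By~\eqref{eq:size}, $|X_i|>(c-c/110)/2$, so
\begin{equation}\label{eq:hyp}
|X_i|\ge3\delta,\qquad|G_i|>27\delta.
\end{equation}
Moreover, for $g,h\in G_i$, all but at most $\delta$ vertices $u\in X_i$ start a path in the graph that follows an edge labeled $h$ and then returns to $X_i$ along an edge labeled $g$. We use this to apply Lemma~\ref{lem:growth}~(2) to two different actions.

First choose an element of $T_0$ that is nowhere zero on the $i$th component. The affine group of $\CC$ acts freely on $\CC\times\CC^*$ by $g(x,\xi)=(g(x),\lambda_g\xi)$. By~\eqref{eq:velocity}, an edge labeled $g$ carries $(u,\dot u)$ to $(v,\dot v)$. Hence the hypotheses of the lemma hold for
\[
F=\{(u,\dot u):u\in X_i\},\qquad S=\{g^{-1}h:g,h\in G_i\}.
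\]
We conclude that $g_0^{-1}g_1$ and $g_0^{-1}g_2$ generate a finite group. Such a group has a fixed point, and its linear coefficients are roots of unity. Since $g_1$ and $g_2$ were arbitrary, all lines of $G$ pass through one affine point. Move this point to the origin and rescale so that $\lambda_{g_0}=1$. Then $g(x)=\lambda_gx$ with $\lambda_g$ a root of unity, so $\A$ is cyclotomic. Since $c\ge2$ lines of $G$ meet at the origin, $0\notin X_i$ for every $i$.

Now assume that the line at infinity belongs to $\A$, and let $\A'$ have the same lattice. The lattice records that $O_1$ and $O_2$ lie on this line and that the common point of the lines of $G$ does not. We may therefore choose coordinates in which the corresponding lines of $\A'$ are the line at infinity and
\[
x=u',\qquad y=v',\qquad y=\lambda'_gx,\qquad\text{with }\lambda'_{g_0}=1.
\]
Here $u'\ne0$ whenever $u\ne0$, and $\lambda'_gu'=v'$ whenever $\lambda_gu=v$.

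Put $\gamma_g=(\lambda_g,\lambda_g')\in(\CC^*)^2$, and let $(\CC^*)^2$ act on itself by multiplication. Given $g_1,g_2$, choose $i$ as before. By~\eqref{eq:hyp} and the statement following it, the lemma applies to
\[
F=\{(u,u'):u\in X_i\},\qquad S=\{\gamma_g^{-1}\gamma_h:g,h\in G_i\}.
\]
Thus $S$ generates a finite group, and $F$ contains more than half of one of its cosets. Both coordinate projections are injective on $F$. They must then be injective on the group, since a non-trivial kernel would split the coset into fibers of size at least two, each containing at most one element of $F$. In particular, $\gamma_{g_1}$ and $\gamma_{g_2}$ generate a finite cyclic group on which both projections are injective.

Let $\Gamma$ be the finite abelian group generated by all of the $\gamma_g$. For a prime $\ell$, the $\ell$-primary parts of the groups $\langle\gamma_g\rangle$ are totally ordered by inclusion, because any two of them lie in a cyclic group. So the $\ell$-primary part of $\Gamma$ lies in a single $\langle\gamma_g\rangle$, and both projections are injective on it. They are therefore injective on $\Gamma$.

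It follows that $\lambda_g\mapsto\lambda_g'$ extends to an automorphism of the group of roots of unity of order dividing $|\Gamma|$. This automorphism is induced by a field automorphism of $\CC$. The Ziegler restrictions of $\A$ and $\A'$ to the line at infinity are defined by
\[
x^ay^b\prod_{g\in G}(y-\lambda_gx)\qquad\text{and}\qquad x^ay^b\prod_{g\in G}(y-\lambda'_gx).
\]
They are conjugate under this field automorphism, so they have the same exponents.
\end{proof}

\section{Terao's conjecture for flexible arrangements}\label{sec:Terao}

We now combine the preceding results. Set
\[
C=\max\{10^7+2,\ 4K+556\}.
\]

\begin{thm}\label{thm:structure}
Let $\A$ be crowded with $\dim T(\A)>C$. Then $\A$ satisfies the standing assumptions of Section~\ref{sec:TwoPoints}, and $\dim T_0\ge550$. In particular, $\A$ is cyclotomic.
\end{thm}
\begin{proof}
Since $\dim T(\A)\le2n$, we have $n\ge1000$. Proposition~\ref{prop:one} with $\varepsilon=10^{-3}$ shows that there are two points of multiplicity greater than $0.499n$. By Proposition~\ref{prop:slanted},
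\[
\dim T_0\ge\dim T(\A)-4-(4K+3)\ge550.
\]
The last assertion follows from Proposition~\ref{prop:cyclotomic}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) is Corollary~\ref{cor:formal}. For (2), if $\A$ is divisionally free, then every realization of $L$ is free by Theorem~\ref{thm:Abe}. Otherwise $\A$ is crowded by Lemma~\ref{lem:reduction}~(1), and Theorem~\ref{thm:structure} applies.

In the notation of Section~\ref{sec:TwoPoints} we have $m_{O_1}\ge a\ge c+2$, so the line at infinity belongs to $\A$ by Lemma~\ref{lem:reduction}~(2). By Proposition~\ref{prop:cyclotomic}, the Ziegler restrictions to this line have the same exponents in all realizations of $L$. All realizations have the same characteristic polynomial, and one of them is free. By Theorem~\ref{thm:Yoshinaga}, they are all free.
\end{proof}

Lemma~\ref{lem:reduction}, Theorem~\ref{thm:structure}, and Proposition~\ref{prop:small} also give the following substitute for Yoshinaga's alternative.

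\begin{cor}\label{cor:trichotomy}
A free complex line arrangement $\A$ is divisionally free, or is cyclotomic, or satisfies $\dim T(\A)\le C$.

Moreover, if a lattice with $n$ lines has both a free and a non-free complex realization, and all of its multiplicities are at most $(n+7)/4$, then its realization space has dimension at most $7$ modulo projective transformations.
\end{cor}

\section{Concluding Remarks and Questions}\label{sec:questions}

Our estimates depend on the characteristic. Let $X$ be a finite additive subgroup of an algebraically closed field of characteristic $p$, with $|X|\ge3$. The lines $x=u$, $y=u$, and $x+y=u$ for $u\in X$ form a crowded arrangement, and it has at least $\dim_{\mathbb{F}_p}X$ independent deformations. For large $X$ it is not cyclotomic, so Theorem~\ref{thm:structure} fails in positive characteristic.

We have not tried to optimize $C$. The families in~\cite{ACKN} have one parameter beyond the projective transformations.

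\begin{ques}
Is there a free complex line arrangement that is neither divisionally free nor cyclotomic and that moves in a family with two parameters modulo projective transformations?
\end{ques}

Our proof of Corollary~\ref{cor:formal} uses the dichotomy in Theorem~\ref{thm:Abe}, which is special to rank three. Terao's conjecture would imply a positive answer to the following question.

\begin{ques}
In arbitrary rank, is every complex realization of the lattice of a free arrangement formal?
\end{ques}

\end{document}
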